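# The Complete Tradeoff Diagram for Convex Relaxations of Best Subset Selection

Claude

*Autonomous unpublished manuscript*

## Abstract

Under linear sparsity the Lasso cannot have full power without false discoveries. Best subset selection can, but at exponential cost. We determine how much of this advantage survives convex relaxation. For least squares with a Gaussian design, $n/p\to\delta$, any noise level and any bounded separable penalty on a bounded set, we give a scalar variational formula for the best value obtainable by semidefinite relaxation. Relaxations of polynomial size come within any fixed tolerance of the formula, and no relaxation of size $\exp(o(p/\log^2p))$ exceeds it. This yields the complete region of power, false discoveries and fit that such relaxations cannot rule out. For best subset selection we also obtain a phase transition in closed form. Below it, every such relaxation misses a constant fraction of the signals, however strong they are. The critical sampling ratio exceeds $1/2$ at every sparsity level.

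## 1 Introduction

In the linear model $y=X\beta+z$ with $X\in\mathbb R^{n\times p}$, many variable selection methods solve

$$\min_{b\in\mathcal A^p}\ f(b),\qquad f(b)=\tfrac12\|y-Xb\|^2+\sum_{i=1}^p\rho(b_i).\tag{1}$$

The penalty $\rho(u)=\lambda|u|$ gives the Lasso. The penalty $\rho(u)=\lambda\mathbf 1\{u\ne0\}$ with $\mathcal A=[-M,M]$ gives best subset selection in the form used by mixed-integer solvers [7]. SCAD and MCP are further examples. The selected set is judged by its true positive proportion (TPP), the fraction of nonzero $\beta_i$ that are selected, and its false discovery proportion (FDP), the fraction of selected variables with $\beta_i=0$.

Suppose $n/p\to\delta$ and a fraction $\epsilon$ of the coefficients is nonzero. Su, Bogdan and Candès [20] proved that the Lasso path stays away from $(\mathrm{TPP},\mathrm{FDP})=(1,0)$. Wang, Yang, Bu and Su [22] found exactly which pairs it reaches, and asked for such diagrams for other penalties. The obstruction is not information-theoretic: for strong signals of equal size, best subset selection approaches $(1,0)$ whenever $\delta>\epsilon$ [20].

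The Lasso is only the simplest convex relaxation of best subset selection. One can add variables and semidefinite constraints, or climb the sum-of-squares hierarchy. This paper computes what all such relaxations can achieve, up to nearly exponential size.

### 1.1 Prior Art and Our Contribution

Stronger relaxations of best subset selection have been developed in [1, 10, 11, 19]. That literature gives sufficient conditions for exactness and comparisons between relaxations, but no limiting value in the proportional regime. Celentano and Montanari [9] established a barrier for symmetric convex penalties, which does not cover relaxations with additional matrix variables. Javanmard, Montanari and Ricci-Tersenghi [15] predicted the behavior of the basic semidefinite program for synchronization problems by the cavity method.

On the negative side, Bandeira, Kunisky and Wein [2] and Ghosh et al. [13] studied certification for the Sherrington–Kirkpatrick model. That model has no signal, and the answer is a spectral bound. Lower bounds against all semidefinite relaxations were introduced by Lee, Raghavendra and Steurer [17] for worst-case constraint satisfaction. They were recently made nearly exponential by Kothari and Lin [16]; see also [24].

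We prove matching upper and lower bounds for random regression instances, with a signal and an arbitrary penalty. Here the answer is not spectral. A relaxation chooses a mean and a variance for each coefficient, and pays for the two through different functionals.

The proof uses Gordon's inequality [14], approximate message passing [5, 6], conditioning of pseudo-distributions [4], pseudo-calibration [3] and the negatively spiked model of [2]. Our smoothing lemma adapts the stopping scheme of [16]. The main new steps are the variational formula, the reduction of every candidate in that formula to one that message passing can reach, and a coupling that turns an arbitrary variance profile into a uniformly random subspace.

## 2 Main Results

The entries of $X$ are i.i.d. $N(0,1/n)$ and $n/p\to\delta\in(0,\infty)$. The $\beta_i$ are i.i.d. copies of $B$, with $\mathbb EB^2<\infty$ and $\mathbb P(B\ne0)=\epsilon\in(0,1)$. The noise is $z\sim N(0,\sigma^2I)$ with $\sigma\ge0$, and $X,\beta,z$ are independent. The set $\mathcal A\subset[-M,M]$ is Borel and has at least two points.

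To keep track of selection errors, we let the penalty in (1) be $\rho(\beta_i,b_i)$, equal to $\rho_0(b_i)$ if $\beta_i=0$ and to $\rho_1(b_i)$ otherwise. Here $\rho_0,\rho_1$ are bounded Borel functions, and an actual procedure has $\rho_0=\rho_1$. We write w.h.p. for "with probability tending to one".

A *relaxation of size $R$* is a map $Q$ from $\mathcal A^p$ to the positive semidefinite $R\times R$ matrices, chosen independently of $(X,z)$. Its *feasible points* are the linear functionals $\tilde{\mathbb E}$ on functions of $b$ with $\tilde{\mathbb E}1=1$ and $\tilde{\mathbb E}Q\succeq0$. Its value is

$$\mathrm{SDP}_Q=\inf_{\tilde{\mathbb E}}\tilde{\mathbb E}f.$$

This covers every semidefinite extended formulation in the sense of [17]. Indeed, if a spectrahedron contains all the $Q(b)$, then it contains $\tilde{\mathbb E}Q$, so its value is at most $\mathrm{SDP}_Q$. For finite $\mathcal A$, level $d$ of the sum-of-squares hierarchy is $Q=\phi\phi^\top$, where $\phi$ lists the indicators of all assignments to at most $d$ coordinates.

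We call a sequence of relaxations *subexponential* if $\log R=o(p/\log^2p)$. This includes sum-of-squares up to level $o(p/\log^3p)$.

### 2.1 The Complete Tradeoff Diagram

**Definition 2.1.** Let $G\sim N(0,1)$ be independent of $B$. A *profile* is a random probability measure $\mu$ on $\mathcal A$, coupled arbitrarily with $(B,G)$. Write $m$ and $v$ for the mean and variance of $\mu$, and put

$$L_1(m)=\frac12\left(\sqrt{\delta\sigma^2+\mathbb E(m-B)^2}-\frac{\mathbb E[Gm]}{\sqrt\delta}\right)_+^2,\qquad L_2(v)=\frac12\left(\sqrt{\mathbb Ev}-\frac{\mathbb E\sqrt v}{\sqrt\delta}\right)_+^2 .$$

The *cost* of the profile is $L_1(m)+L_2(v)+\mathbb E\int\rho(B,u)\,\mu(du)$. Let $V$ be the infimum of the cost over all profiles.

**Theorem 1 (The value of convex relaxation).** *Under the assumptions above:*

*(a) For every $\eta>0$ there are relaxations of size polynomial in $p$, not depending on $(X,y,\beta)$, with $\mathrm{SDP}_Q\ge p(V-\eta)$ w.h.p. For finite $\mathcal A$, a fixed level of the sum-of-squares hierarchy suffices.*

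*(b) For every subexponential sequence of relaxations, even one depending on $\beta$, and every $\eta>0$, we have $\mathrm{SDP}_Q\le p(V+\eta)$ w.h.p.*

The term $L_1$ is the residual functional familiar from the analysis of the Lasso. The term $L_2$ is the price of hedging between several values of a coefficient. It vanishes when $(\mathbb E\sqrt v)^2\ge\delta\,\mathbb Ev$, that is, when the variance is spread widely enough to hide in the null space of $X$.

For a convex penalty on an interval, hedging is useless and $V$ reduces to the usual formula. For best subset selection, minimizing over $\mu$ with given $(m,v)$ turns the penalty term into

$$\lambda\,\mathbb E\max\left\{\frac{m^2}{m^2+v},\ \frac{m^2+v}{M^2}\right\},\qquad m^2+v\le M^2,$$

with $0/0=0$.

Now suppose $0\in\mathcal A$. A feasible point has false and true discovery counts

$$\mathrm{FD}=\sum_{i:\beta_i=0}\tilde{\mathbb E}\mathbf 1\{b_i\ne0\},\qquad \mathrm{TD}=\sum_{i:\beta_i\ne0}\tilde{\mathbb E}\mathbf 1\{b_i\ne0\}.$$

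We set $\mathrm{TPP}=\mathrm{TD}/\|\beta\|_0$ and $\mathrm{FDP}=\mathrm{FD}/(\mathrm{FD}+\mathrm{TD})$. Let $\mathcal K_Q$ be the set of triples $(\mathrm{FD}/p,\mathrm{TD}/p,r)$ over all feasible points and all $r\ge\tilde{\mathbb E}\|y-Xb\|^2/(2p)$. Let $\mathcal K$ be the closed convex hull of the triples

$$\Big(\mathbb E\big[\mathbf 1_{B=0}\,\mu(\mathcal A\setminus\{0\})\big],\ \mathbb E\big[\mathbf 1_{B\ne0}\,\mu(\mathcal A\setminus\{0\})\big],\ r\Big),\qquad r\ge L_1(m)+L_2(v).$$

**Theorem 2 (The complete diagram).** *Fix $\eta>0$.*

*(a) For a suitable relaxation of polynomial size, w.h.p. every point of $\mathcal K_Q$ is within $\eta$ of $\mathcal K$.*

*(b) For every subexponential relaxation, w.h.p. every point of $\mathcal K$ is within $\eta$ of $\mathcal K_Q$.*

Thus the TPP–FDP diagram at fit $r$ consists of the pairs $(x_1/\epsilon,\ x_0/(x_0+x_1))$ with $(x_0,x_1,r)\in\mathcal K$.

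### 2.2 The Phase Transition

Consider best subset selection with $|B|<M$ almost surely. Put $c(B)=M^2/B^2$ for $B\neq0$ and $c(0)=-1$. Define

$$\delta_\star=\inf\left\{\mathbb E\frac1{1-\theta c(B)}:\ \theta\ge0,\ \theta c(B)<1\text{ a.s.}\right\}.\tag{2}$$

Let $Q_0$ be block diagonal, with blocks

$$(1,b)(1,b)^\top,\quad (\mathbf 1_{b_i\ne0},b_i)(\mathbf 1_{b_i\ne0},b_i)^\top,\quad M^2\mathbf 1_{b_i\ne0}-b_i^2,\quad \mathbf 1_{b_i=0}.$$

This is the relaxation of [11] with a box constraint. Call a feasible point *optimal* if $\tilde{\mathbb E}f\le\mathrm{SDP}_Q+1$. By scaling, strong signals correspond to small $\lambda$ and small $\sigma^2/\lambda$.

**Theorem 3.** *(a) Let $\delta>\delta_\star$ and $\eta>0$. If $\lambda$ and $\sigma^2/\lambda$ are small enough, then w.h.p. every optimal point of $Q_0$ has $\mathrm{TPP}\ge1-\eta$ and $\mathrm{FDP}\le\eta$.*

*(b) Let $\delta<\delta_\star$. There is $c_0>0$ such that the following holds whenever $\lambda$ and $\sigma^2/\lambda$ are small enough. For every subexponential relaxation containing the blocks of $Q_0$, w.h.p. every optimal point has $\mathrm{TPP}\le1-c_0$. If $\delta>\epsilon$, it also has $\mathrm{FDP}\ge c_0$.*

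Minimizing (2) gives three cases.

*Case 1.* If $\mathbb Ec(B)\ge0$, or if the nonzero effects come arbitrarily close to zero, then $\delta_\star=1$. This includes every $\epsilon\ge1/2$.

*Case 2.* If all nonzero effects have size $\alpha M$ with $\alpha^2>\epsilon/(1-\epsilon)$, then
$$\delta_\star=\frac{(\sqrt{1-\epsilon}+\alpha\sqrt\epsilon)^2}{1+\alpha^2}.$$

*Case 3.* For every prior with $\epsilon\le1/2$, the bound $c(B)\ge1$ on $\{B\ne0\}$ gives $\delta_\star\ge\frac12+\sqrt{\epsilon(1-\epsilon)}$.

For example, take $\epsilon=0.3$. Exact best subset selection needs $\delta>0.3$, and the Donoho–Tanner threshold is about $0.646$. Subexponential relaxations of best subset selection need $\delta\ge0.958$.

## 3 Proofs

Throughout we condition on $\beta$. We use only that the empirical law of $(\beta_i,\mathbf 1_{\beta_i\ne0})$ converges in the Wasserstein distance $W_2$. Constants $C$ never depend on $p$.

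We use Gordon's inequality in the following form [14, 21]. Let $\mathbf G$, $g$, $h$ be a standard Gaussian matrix and two independent standard Gaussian vectors of matching sizes. If $w$ and $\psi$ are continuous functions on a compact set, then

$$\mathbb P\Big(\min\big\{\tfrac12\|\mathbf Gw\|^2+\psi\big\}<t\Big)\le2\,\mathbb P\Big(\min\big\{\tfrac12(\|h\|\|w\|-\langle g,w\rangle)_+^2+\psi\big\}\le t\Big).\tag{3}$$

We also use the identity

$$(x-y)_+^2=\sup_{0\le a<1}\Big\{ax^2-\frac a{1-a}y^2\Big\},\qquad x,y\ge0.\tag{4}$$

For negative $y$, (4) holds with "$\ge$".

### 3.1 Proof of Part (a) of Theorem 1

The first two lemmas show that a covariance matrix without large eigenvalues must pay $L_2$.

**Lemma 3.1.** *Fix $a\in(0,1)$ and $C$. Let $A$ be a deterministic diagonal matrix with entries in $[1/C,C]$ and $\frac a{1-a}\operatorname{tr}A^{-1}\le n$. Then, uniformly in $A$,*

$$\lambda_{\min}(X^\top X+A)\ge a-o_{\mathbb P}(1).$$

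*Moreover, for all $\omega,C'>0$ there is a constant $k$ such that, for large $p$ and with probability at least $1-e^{-C'p}$, at most $k$ eigenvalues of $X^\top X+A$ lie below $a-\omega$.*

*Proof.* Apply (3) to $\frac12\|Xu\|^2+\frac12u^\top Au$ on the unit sphere. By (4) and Cauchy–Schwarz, twice the auxiliary objective is at least

$$a\frac{\|h\|^2}n+\Big(1-\frac a{1-a}\cdot\frac{g^\top A^{-1}g}n\Big)u^\top Au\ \ge\ a-o_{\mathbb P}(1).$$

This proves the first claim.

Stack $X$ on top of $A^{1/2}$. The sum of the $k$ smallest singular values of the stacked matrix has mean at least $k(\sqrt a-o(1))$. By the Hoffman–Wielandt inequality, this sum is a $\sqrt{k/n}$-Lipschitz function of $\sqrt nX$. Hence the $k$th smallest singular value is below $\sqrt a-\omega'$ with probability at most $\exp(-kn\omega'^2/8)$. Take $\omega'$ small and then $k$ large. ∎

For a vector $\mathbf v$, let $L_2(\mathbf v)$ denote $L_2$ computed with empirical averages.

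**Lemma 3.2.** *For every $\eta>0$ there is $\kappa>0$ such that the following holds w.h.p. Every $\Gamma\succeq0$ with diagonal $\mathbf v\in[0,M^2]^p$ and $\|\Gamma\|_F\le\kappa p$ satisfies*

$$\tfrac12\operatorname{tr}(X\Gamma X^\top)\ge p\,(L_2(\mathbf v)-\eta).$$

*Proof.* Fix $\omega>0$. Round $\sqrt{v_i}$ up to a positive multiple $d_i$ of $\omega$. For $a\in\omega\mathbb N\cap(0,1)$ put

$$A_{ii}=\frac a{1-a}\cdot\frac{\sum_jd_j}{n\,d_i}.$$

There are at most $e^{Cp}$ such pairs $(a,A)$, and each meets the hypothesis of Lemma 3.1. So w.h.p. the second conclusion of that lemma holds for all of them, with a single $k$. Therefore

$$\operatorname{tr}(X\Gamma X^\top)\ge\sum_i(a-A_{ii})v_i-\omega M^2p-k\|\Gamma\|_{\rm op}\ge a\sum_iv_i-\frac a{1-a}\frac{(\sum_id_i)^2}n-\omega M^2p-k\kappa p.$$

Maximize over $a$ using (4), with the trivial bound standing in for $a=0$. Rounding the maximizer down to the grid loses at most $\omega M^2p$. Choose $\omega$ and then $\kappa$ small. ∎

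*Proof of Theorem 1(a).* First let $\mathcal A$ be finite, and let $\tilde{\mathbb E}$ be feasible for level $d$. It defines consistent probability distributions on all sets of at most $d$ coordinates.

We condition as in [4]. Given an assignment to at most $d-2$ coordinates, we obtain marginals $\mu_i$, a mean vector $\mathbf m$ and a covariance matrix $\Gamma\succeq0$. Conditioning further on $b_j$ lowers the expected variance of $b_i$ by at least $\Gamma_{ij}^2/M^2$. Choose the successive coordinates at random and telescope. This gives a set of at most $d-2$ coordinates for which the average of $\|\Gamma\|_F^2$ over assignments is at most $M^4p^2/(d-1)$.

For large $d$, Markov's inequality shows that $\|\Gamma\|_F\le\kappa p$ outside a set of assignments of arbitrarily small weight. On that set the conditional value of $f$ is at least $-Cp$. On the other assignments, Lemma 3.2 bounds it below by

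$$\tfrac12\|y-X\mathbf m\|^2+pL_2(\mathbf v)+\sum_i\int\rho(\beta_i,u)\,\mu_i(du)-\eta p.\tag{5}$$

Apply (3) to the minimum of (5) over all $(\mu_1,\dots,\mu_p)$, treating the noise as one more Gaussian column. Up to a uniform $o_{\mathbb P}(p)$, the first term is replaced by

$$\frac p2\left(\sqrt{\delta\sigma^2+\|\mathbf m-\beta\|^2/p}-\frac{\langle g,\mathbf m\rangle}{p\sqrt\delta}\right)_+^2 .$$

The empirical law of $(\beta_i,\mathbf 1_{\beta_i\ne0},g_i)$ converges in $W_2$ to that of $(B,\mathbf 1_{B\ne0},G)$. An optimal coupling therefore turns any $(\mu_i)$ into a profile with the same cost up to a uniform $o_{\mathbb P}(1)$. So (5) is at least $p(V-2\eta)$ w.h.p. This settles the finite case.

For general $\mathcal A$, split it into finitely many cells on which $u$, $\rho_0$ and $\rho_1$ each oscillate by at most $\zeta$. Let $\bar b$ be the rounding of $b$ to fixed representatives of the cells. Take the level-$d$ relaxation for $\bar b$, and add the blocks

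$$(1,b,\bar b)(1,b,\bar b)^\top,\qquad \zeta^2-(b_i-\bar b_i)^2,\qquad \zeta\pm(\rho_j(b_i)-\rho_j(\bar b_i)).$$

Then $\tilde{\mathbb E}\|X(b-\bar b)\|^2\le\|X\|^2\zeta^2p$. By Cauchy–Schwarz, $\tilde{\mathbb E}f(b)\ge\tilde{\mathbb E}f(\bar b)-C\zeta p$, with $C$ independent of $\zeta$. Restricting $\mathcal A$ to the representatives can only increase $V$, so the finite case applies. ∎

### 3.2 Proof of Part (b) of Theorem 1

We realize the means of a profile by message passing, and hide its variances in a random subspace. We then show that no subexponential relaxation can certify that this subspace is far from all vectors with the prescribed coordinate values. The three lemmas are proved in the appendices.

**Lemma 3.3 (Means).** *For every $\eta>0$ there are a finite set $\mathcal A_0\subset\mathcal A$ and a profile on $\mathcal A_0$, of cost at most $V+\eta$, with the following property. On an enlarged probability space there are a $\sigma$-field $\mathcal F$, a matrix $W$, and $\mathcal F$-measurable laws $\mu_1,\dots,\mu_p$ with full support on $\mathcal A_0$, such that:*

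1. *Their means $\mathbf m$ satisfy, w.h.p.,*
$$\tfrac12\|y-X\mathbf m\|^2+\sum_i\int\rho(\beta_i,u)\,\mu_i(du)\le p\Big(L_1(m)+\mathbb E\int\rho\,d\mu+\eta\Big).$$
2. *Their variances $v_i$, and $v$, are bounded below by a positive constant. The empirical law of the $v_i$ converges in probability to the law of $v$.*
3. *$W$ has the law of $X$ and is independent of $\mathcal F$, and $X-W$ has bounded rank.*

**Lemma 3.4 (Variances).** *Split the coordinates into a fixed number $q$ of blocks of size $p/q+O(1)$. Let $D$ be diagonal and equal to a constant $d_j>0$ on block $j$. Write $L_2(D^2)$ for $L_2$ at the uniform law on $d_1^2,\dots,d_q^2$.*

*For every $\eta>0$ there are $\theta\in(0,1)$, a constant $C$, and a coupling of $W$ with a standard Gaussian $\lfloor\theta p\rfloor\times p$ matrix $Y$, such that w.h.p.*

$$\|WDs\|^2\le(2L_2(D^2)+\eta)\|s\|^2+C\|Ys\|^2/p\qquad\text{for all }s\in\mathbb R^p.$$

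For $Q$ defined on a finite set, let $\operatorname{cone}(Q)$ be the set of functions $\operatorname{tr}(AQ(\cdot))$ with $A\succeq0$.

**Lemma 3.5 (No certificate).** *Fix $\theta\in(0,1)$ and $\omega,C_0>0$. Let $s\in\mathbb R^p$ have independent, finitely supported coordinates with mean $0$, variance $1$ and $|s_i|\le C_0$. Let $|h_i|\le C_0$ and $\mathbb Eh_i(s_i)=0$. Let $Q$ be a subexponential relaxation on the support of $s$.*

*Let $\mathcal G$ be the set of $\lfloor\theta p\rfloor\times p$ matrices $Y$ for which there exist $\ell,\Theta$ with $\|\ell\|\le C_0\sqrt p$ and $\|\Theta\|_F\le C_0$ such that*

$$F(s):=C_0\|Ys\|^2/p+\langle\ell,s\rangle+s^\top\Theta s+\sum_ih_i(s_i)-\omega p\ \in\ \operatorname{cone}(Q).\tag{6}$$

*Then, for standard Gaussian $Y$, $\mathbb P(Y\in\mathcal G)$ does not tend to one along any subsequence.*

We need a standard normalization, in the spirit of [8]. Let $Q$ be defined on a finite set, and restrict it to the range of $\sum_xQ(x)$. Choose a probability vector $\pi$ maximizing $\det\sum_x\pi_xQ(x)$, and conjugate $Q$ so that this sum equals $I$. The first-order condition for $\pi$ gives the first bound below, and averaging over $\pi$ gives the second:

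$$\operatorname{tr}Q(x)\le R,\qquad \operatorname{tr}A\le\max_x\operatorname{tr}(AQ(x))\quad\text{for }A\succeq0.\tag{7}$$

In particular, $\operatorname{cone}(Q)$ is closed. If it contains the constant $1$, then

$$\mathrm{SDP}_Q\ge t\quad\Longrightarrow\quad f-t\in\operatorname{cone}(Q).\tag{8}$$

Otherwise, take a functional that is nonnegative on the cone and negative on $f-t$. Adding a small multiple of a point evaluation and normalizing gives a feasible point of value below $t$.

*Proof of Theorem 1(b).* Add the blocks $(1,b)(1,b)^\top$ and $M^2-b_i^2$ to $Q$. This can only raise its value. Suppose that, along a subsequence, $\mathrm{SDP}_Q\ge p(V+3\omega)$ with probability bounded away from zero.

Every feasible point has $\tilde{\mathbb E}\|b\|^2\le M^2p$. So, on the event that $\|X\|$ and $\|z\|/\sqrt p$ are bounded, $\mathrm{SDP}_Q$ is $C\sqrt p$-Lipschitz in the underlying standard Gaussian variables. By Gaussian isoperimetry, $\mathrm{SDP}_Q\ge p(V+2\omega)$ w.h.p. along the subsequence.

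Take $\eta$ small and apply Lemma 3.3. Restricting $Q$ to $\mathcal A_0^p$ can only raise its value. By (8), w.h.p.

$$f-p(V+2\omega)\in\operatorname{cone}(Q)\quad\text{on }\mathcal A_0^p.\tag{9}$$

Put $s_i=(b_i-m_i)/\sqrt{v_i}$. Under $\bigotimes_i\mu_i$, these variables are independent, bounded and standardized. With $\circ$ denoting the entrywise product,

$$f(b)=\tfrac12\|y-X\mathbf m\|^2+\langle\ell,s\rangle+\tfrac12\|X(\sqrt{\mathbf v}\circ s)\|^2+\sum_i\rho(\beta_i,b_i),$$

where $\ell=-\sqrt{\mathbf v}\circ X^\top(y-X\mathbf m)$ has norm $O(\sqrt p)$ w.h.p.

Sort the $v_i$ and cut them into $q$ nearly equal blocks. Let $d_j$ be the average of the quantile function of $\sqrt v$ over the $j$th of $q$ equal intervals. For large $q$ we have, w.h.p.,

$$\sum_i(\sqrt{v_i}-D_{ii})^2\le\eta^2p,\qquad L_2(D^2)\le L_2(v)+C_1\eta.$$

Here and below, $C_1$ does not depend on $\eta$. Apply Lemma 3.4 conditionally on $\mathcal F$. Then w.h.p., as quadratic forms in $s\in\mathbb R^p$,

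$$\begin{aligned}\|X(\sqrt{\mathbf v}\circ s)\|^2\le{}&(1+\eta)(2L_2(D^2)+\eta)\|s\|^2+C\|Ys\|^2/p\\&+(2+2/\eta)\Big(\|(X-W)Ds\|^2+C_1\sum_i(\sqrt{v_i}-D_{ii})^2s_i^2\Big).\end{aligned}\tag{10}$$

The form $\|(X-W)Ds\|^2$ has bounded rank and bounded norm, hence bounded Frobenius norm.

Substitute (10) into $f-p(V+2\omega)$, and center all the separable terms under $\bigotimes_i\mu_i$. The centered terms $h_i$ are bounded and $\mathcal F$-measurable. By Lemma 3.3, the remaining constant is at most $p(C_1\eta-2\omega)$, which is below $-\omega p$ for small $\eta$.

We obtain a function of the form (6). It exceeds $f-p(V+2\omega)$ by a positive semidefinite quadratic form in $s$ plus a nonnegative constant. Both lie in $\operatorname{cone}(Q)$, because $s$ is affine in $b$. So (9) shows that $Y\in\mathcal G$ w.h.p.

Given $\mathcal F$, the matrix $Y$ is standard Gaussian. Fixing realizations of $\mathcal F$ along which the conditional probability tends to one contradicts Lemma 3.5. ∎

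### 3.3 Proofs of Theorems 2 and 3

*Proof of Theorem 2.* Take $\rho_j(u)=\theta_j\mathbf 1_{u\ne0}$ with $\theta_0,\theta_1\in\mathbb R$. Then $\mathrm{SDP}_Q/p$ and $V$ are the infima of $\theta_0x_0+\theta_1x_1+r$ over $\mathcal K_Q$ and $\mathcal K$, respectively.

For (a), use the relaxation of Section 3.1 with $\{0\}$ as one of the cells. For (b), add the blocks of $Q_0$, which only shrinks $\mathcal K_Q$. In both cases, w.h.p. the two sets are upward closures in $r$ of uniformly bounded convex sets.

The support functions of those bounded sets are uniformly Lipschitz. Directions with positive last coordinate are dense in the upper hemisphere. So it suffices to compare the infima in finitely many such directions, and Theorem 1 does this. ∎

*Proof of Theorem 3.* Write $e=b-\beta$, $c_i=c(\beta_i)$ and $S=\{i:\beta_i\ne0\}$. The blocks of $Q_0$ give $0\le\tilde{\mathbb E}\mathbf 1_{b_i\neq0}\le1$ and

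$$\tilde{\mathbb E}e_i^2\le M^2\,\tilde{\mathbb E}\mathbf 1_{b_i\ne0}\quad(i\notin S),\qquad \tilde{\mathbb E}e_i^2\ge\beta_i^2\,\tilde{\mathbb E}\mathbf 1_{b_i=0}\quad(i\in S).\tag{11}$$

Comparing an optimal point with $b=\beta$ shows that, w.h.p.,

$$\tilde{\mathbb E}\|Xe\|^2\le C(\lambda+\sigma^2)p,\qquad \tilde{\mathbb E}\|b\|_0\le|S|+C(\sigma^2/\lambda)p+o(p).\tag{12}$$

(a) Choose $\theta$ in (2) with $\mathbb E(1-\theta c)^{-1}<\delta$. Decreasing $\theta$ slightly if it is positive, we may assume that $\theta c$ is bounded away from $1$. Apply Lemma 3.1 with $A=a(1-\zeta)(I-\theta\operatorname{diag}(c_i))$ and small $a,\zeta$. This gives, w.h.p.,

$$X^\top X\succeq a\theta\operatorname{diag}(c_i)+a_1I$$

for a constant $a_1>0$. By (11), $\sum_ic_i\tilde{\mathbb E}e_i^2\ge M^2(|S|-\tilde{\mathbb E}\|b\|_0)$. Together with (12), this yields

$$\tilde{\mathbb E}\|e\|^2\le C(\lambda+\sigma^2+\sigma^2/\lambda)p+o(p).$$

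The second inequality in (11) now makes the TPP close to $1$. The second inequality in (12) then makes the FDP close to $0$.

(b) Call $w=w(B)\ge0$ *admissible* if it is bounded and vanishes unless $B=0$ or $|B|$ lies in some compact subset of $(0,M)$. We claim that some admissible $w$ satisfies

$$\mathbb E[cw]>0,\qquad(\mathbb E\sqrt w)^2-\delta\,\mathbb Ew>0.$$

Both functionals are concave, and the first is positive for some $w$. If the claim failed, separation would give $\theta\ge0$ such that $(\mathbb E\sqrt w)^2\le\delta\,\mathbb E[(1-\theta c)w]$ for all admissible $w$. This forces $\theta c<1$ almost surely. Taking $w=(1-\theta c)^{-2}$ on an increasing sequence of sets then gives $\mathbb E(1-\theta c)^{-1}\le\delta$, contrary to $\delta<\delta_\star$.

Use this $w$ and a small $t>0$ to define a profile.

- If $B=0$, put mass $tw/(2M^2)$ at each of $\pm M$ and the rest at $0$.
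- If $B\ne0$, put mass $\pi=B^2/(B^2+tw)$ at $B/\pi$ and the rest at $0$.

Then $m=B$ and $v=tw$, so $L_1=\delta\sigma^2/2$ and $L_2=0$. The expected mass away from zero is $\epsilon-t\,\mathbb E[cw]/M^2+O(t^2)$. Hence $V\le\delta\sigma^2/2+\lambda(\epsilon-c_1)$, with $c_1>0$ independent of $\lambda$ and $\sigma$.

By Theorem 1(b), w.h.p. every optimal point has $\tilde{\mathbb E}\|b\|_0\le(\epsilon-c_1/2)p$ once $\sigma^2/\lambda$ is small. This bounds the TPP away from $1$.

By (11), it also gives $\tilde{\mathbb E}\|e_S\|^2\ge c_2p$. If $\delta>\epsilon$, the smallest singular value of $X_S$ is bounded below w.h.p. So (12) forces $\tilde{\mathbb E}\|e_{S^c}\|^2\ge c_3p$ when $\lambda+\sigma^2$ is small. By (11) again, $\mathrm{FD}\ge c_3p/M^2$. ∎

## 4 Conclusions and Future Works

For Gaussian regression with a separable penalty, one scalar formula describes the best semidefinite relaxation at every size from large polynomial to $\exp(o(p/\log^2p))$. It gives the complete diagram of power, false discoveries and fit. It also shows that the selection advantage of the $\ell_0$ objective is lost under relaxation unless $n$ is at least $\delta_\star p$.

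The results concern relaxations whose constraints are fixed before the design is seen. They do not rule out other efficient selection rules. For instance, thresholding the Lasso can succeed below $\delta_\star$.

Three questions remain. The first is whether the factor $\log^2p$ can be removed; it arises only in Lemma B.1. The second is for which penalties the lowest level of the hierarchy already attains $V$. The third is what replaces $V$ for correlated designs, where higher levels may exploit local structure.

## Appendices

## A Realizing a Profile

*Proof of Lemma 3.3.*

**Regularization.** Start with a nearly optimal profile, and round it to a finite set $\mathcal A_0$ with at least two points, as in Section 3.1. Write $\mu=\pi(B,\xi,G)$, where $\xi$ is an independent Gaussian vector. Approximate $\pi$ in $L^2$ by a Lipschitz map into the simplex with all entries bounded below. These steps change the cost by arbitrarily little, and they keep $v$ bounded below.

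If $m=B$ almost surely, evaluate $\pi$ at $\beta_i$ and independent Gaussians, and take $W=X$. Then $\|\mathbf m-\beta\|^2=o_{\mathbb P}(p)$ and the lemma follows. Otherwise put

$$\tau^2=\sigma^2+\frac{\mathbb E(m-B)^2}\delta,\qquad\alpha=\frac{\mathbb E[Gm]}{\delta\tau},\qquad\text{so that}\quad L_1(m)=\tfrac12\delta\tau^2(1-\alpha)_+^2.$$

We may assume $\alpha\ge0$, by flipping $G$. If $\alpha>1$, replace the argument $G$ by $G/\alpha+\sqrt{1-\alpha^{-2}}\,\xi'$, where $\xi'$ is a new coordinate of $\xi$. This makes $\alpha=1$ and leaves the cost unchanged. So assume $0\le\alpha\le1$.

**Stabilization.** For standard Gaussians $G,G'$ with correlation $x\in[0,1]$, define

$$\psi(x)=\tau^{-2}\Big(\sigma^2+\delta^{-1}\mathbb E\big[(m(B,\xi,G)-B)(m(B,\xi,G')-B)\big]\Big).$$

By the Hermite expansion, $\psi$ is continuous and nondecreasing, with $\psi(0)\ge0$ and $\psi(1)=1$. Let $x_*$ be its smallest fixed point.

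Suppose $x_*<1$. Write $G=\sqrt{x_*}\,G_1+\sqrt{1-x_*}\,G_2$, and let the new profile be $\mathbb E_{G_2}\pi$, coupled with $(B,G_1)$. Its penalty term is unchanged. Its mean and variance are

$$\tilde m=\mathbb E_{G_2}m,\qquad\tilde v=\mathbb E_{G_2}v+w,\qquad\text{where } w=\operatorname{Var}_{G_2}(m).$$

The fixed point equation gives $\tilde\tau^2=x_*\tau^2$. Gaussian integration by parts gives $\mathbb E[G_1\tilde m]=\sqrt{x_*}\,\mathbb E[Gm]$. Hence $L_1(\tilde m)=x_*L_1(m)$. Also,

$$\mathbb Ew=(1-x_*)\delta\tau^2,\qquad\mathbb E\sqrt w\ge\mathbb E[G_2m]=\sqrt{1-x_*}\,\mathbb E[Gm].$$

Hence $L_2(w)\le(1-x_*)L_1(m)$.

The functional $L_2$ is subadditive, by (4) and the inequality $(\mathbb E\sqrt{v+w})^2\ge(\mathbb E\sqrt v)^2+(\mathbb E\sqrt w)^2$. With Jensen's inequality, this gives $L_2(\tilde v)\le L_2(v)+L_2(w)$. So the cost has not increased.

If $\tilde m=B$, we are in the trivial case above. Otherwise $x_*>0$, the value of $\alpha$ is unchanged, and $\psi$ becomes $\psi(x_*x)/x_*$. We may therefore assume that $\psi(x)>x$ on $[0,1)$.

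**Message passing.** Draw independent $\xi_i$ and an independent standard Gaussian vector $g^0$. Put $r^{-1}=0$ and iterate

$$e^t_i=m(\beta_i,\xi_i,g^t_i)-\beta_i,\qquad r^t=z-Xe^t+\alpha r^{t-1},\qquad g^{t+1}=(X^\top r^t+e^t)/\tau .$$

The state evolution theorem for Lipschitz nonlinearities [5, 6] states the following. For fixed $T$, the empirical law of $(\beta_i,\mathbf 1_{\beta_i\ne0},\xi_i,g_i^0,\dots,g_i^T)$ converges to that of $(B,\mathbf 1_{B\ne0},\xi,G^0,\dots,G^T)$. The $G^t$ are centered, jointly Gaussian and independent of $(B,\xi)$, with $G^0$ independent of the rest. Writing $m^t=m(B,\xi,G^t)$,

$$\tau^2\,\mathbb E[G^{s+1}G^{t+1}]=\lim\frac{\langle r^s,r^t\rangle}n=\sigma^2+\frac{\mathbb E[(m^s-B)(m^t-B)]}\delta .$$

Thus each $G^t$ has variance one. The correlations $x_t=\mathbb E[G^tG^{t+1}]$ satisfy $x_0=0$ and $x_{t+1}=\psi(x_t)$, so $x_t\uparrow1$.

Set $\mu_i=\pi(\beta_i,\xi_i,g_i^T)$. Then $y-X\mathbf m=r^T-\alpha r^{T-1}$, and so

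$$\frac{\|y-X\mathbf m\|^2}{2p}\to\tfrac12\delta\tau^2(1-2\alpha x_T+\alpha^2).$$

The right side tends to $L_1(m)$ as $T\to\infty$. This proves statements 1 and 2.

Let $\mathcal F$ be generated by $\beta$, $z$, $\xi$, $g^0$ and the products $Xe^t$, $X^\top r^t$ for $t\le T$. Each vector multiplied by $X$ or $X^\top$ is determined by the earlier information. Let $P$ and $P'$ project onto the orthogonal complements of the spans of the $r^t$ and of the $e^t$. Given $\mathcal F$, the matrix $PXP'$ has the law of $PX'P'$, where $X'$ is an independent copy of $X$. Then $W=PXP'+X'-PX'P'$ satisfies statement 3. ∎

*Proof of Lemma 3.4.* Let $\Pi_j$ be the projection onto block $j$, and write $L_2=L_2(D^2)$.

**A covariance matrix.** Consider matrices $\Gamma(W)$ that are finite nonnegative combinations of the $\Pi_j$ and of matrices $\varphi(W^\top W-\Lambda)$. Here $\varphi\ge0$ is continuous, and $\Lambda$ is diagonal and constant on blocks. Such a $\Gamma$ has bounded norm w.h.p. It satisfies $\Gamma(WO)=O^\top\Gamma(W)O$ for every block-diagonal orthogonal $O$.

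By asymptotic freeness and polynomial approximation, the vector

$$p^{-1}\big(\operatorname{tr}\Pi_1\Gamma,\dots,\operatorname{tr}\Pi_q\Gamma,\ \operatorname{tr}W\Gamma W^\top\big)$$

has a deterministic limit. Let $\mathcal C$ be the closed convex cone generated by these limits and by $(0,\dots,0,1)$. We claim that $(d_1^2/q,\dots,d_q^2/q,\,2L_2)\in\mathcal C$.

If not, a linear functional is nonnegative on $\mathcal C$ and negative at this point. Its last coefficient is nonnegative. It cannot be zero, as one sees by testing $\Gamma=\Pi_j$. So there is a block-constant $\Lambda$ such that

$$\lim p^{-1}\operatorname{tr}\big((W^\top W-\Lambda)\Gamma\big)\ge0\ \text{ for all such }\Gamma,\qquad\operatorname{avg}_j(\Lambda_jd_j^2)>2L_2.$$

Taking $\varphi$ to be the negative part shows that the limiting spectral law of $W^\top W-\Lambda$ is supported on $[0,\infty)$. Its Stieltjes transform $\mathsf s$ is therefore finite and positive at every $x<0$. It satisfies the Marchenko–Pastur equation [18]

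$$\mathsf s=\operatorname{avg}_jA_j^{-1},\qquad A_j=a-\Lambda_j-x,\qquad a=(1+\mathsf s/\delta)^{-1}\in(0,1).$$

The $A_j$ are positive for very negative $x$. They stay positive for all $x<0$, since otherwise $\mathsf s$ would blow up. By Cauchy–Schwarz, the identity $1/\mathsf s=a/(\delta(1-a))$ and (4),

$$\operatorname{avg}(\Lambda_jd_j^2)\le(a-x)\operatorname{avg}(d_j^2)-\frac{a}{1-a}\cdot\frac{(\operatorname{avg}d_j)^2}\delta\le2L_2-x\operatorname{avg}(d_j^2).$$

Letting $x\uparrow0$ gives a contradiction. This proves the claim.

Hence, for any $\zeta>0$, we can choose $\Gamma\succ0$ such that $\Gamma'=D^{-1}\Gamma D^{-1}$ satisfies, w.h.p.,

$$\Big|\frac{\operatorname{tr}\Pi_j\Gamma'}{\operatorname{tr}\Pi_j}-1\Big|\le\zeta\quad\text{for all }j,\qquad\operatorname{tr}(WD\Gamma'DW^\top)\le p(2L_2+\zeta).$$

**A uniformly random subspace.** Let $r=p-\lfloor\theta p\rfloor$. Let $Z$ be an independent standard Gaussian $p\times r$ matrix, and put $\Xi=\Gamma'^{1/2}Z$, with row blocks $\Xi_j$.

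For any matrix $H$ of bounded norm that is independent of $Z$, we have $\|Z^\top HZ-(\operatorname{tr}H)I\|\le C\sqrt{rp}$ w.h.p. This follows from the Hanson–Wright inequality and a net argument. So, for $\theta$ close enough to $1$, w.h.p.

$$\Big\|\frac{\Xi_j^\top\Xi_j}{\operatorname{tr}\Pi_j}-I\Big\|\le2\zeta,\qquad\|WD\Xi\|^2\le p(2L_2+2\zeta).$$

The law of $\Xi$ is invariant under block-diagonal orthogonal matrices. Hence the polar factors $U_j=\Xi_j(\Xi_j^\top\Xi_j)^{-1/2}$ are independent and uniformly distributed. Let $S_j$ be independent $r\times r$ Wishart matrices with $\operatorname{tr}\Pi_j$ degrees of freedom. The matrix $Z'$ with row blocks $U_jS_j^{1/2}$ is then standard Gaussian. For $\theta$ close to $1$, we have $\|Z'-\Xi\|\le3\zeta\sqrt p$ w.h.p.

The column space $E$ of $Z'$ is thus a uniformly random $r$-dimensional subspace. If $\zeta$ is small and $\theta$ is close to $1$, then w.h.p.

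$$\|WDu\|^2\le(2L_2+\eta/2)\|u\|^2\qquad\text{for all }u\in E.$$

Draw $Y$ from the standard Gaussian law conditioned on $\ker Y=E$. Then $Y$ is standard Gaussian, and w.h.p. $\|P_{E^\perp}s\|^2\le C\|Ys\|^2/p$ for all $s$. Splitting $s$ along $E$ and $E^\perp$ finishes the proof. ∎

## B Smoothing and Planting

Let $T_t$ be the Ornstein–Uhlenbeck semigroup, which multiplies the $k$th Wiener chaos by $e^{-kt}$. Let $\mathcal S_K$ be the cone of finite sums $\sum_jP_jP_j^\top$, where the $P_j$ are $R\times R$ matrix polynomials of degree at most $K$. The semigroup preserves $\mathcal S_K$. Norms of matrix-valued functions use the Frobenius norm and the standard Gaussian measure.

The stopping rule in the next proof is that of Kothari and Lin [16, Section 3.1], who bound Fourier moments of a factor on the Boolean cube. We need $L^2$ approximation of the product itself. We obtain it by analytic continuation of the semigroup, in the spirit of [12].

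**Lemma B.1.** *For each $t>0$ there are $c,C>0$, independent of the dimension, such that every measurable $R\times R$ matrix function with $0\preceq A\preceq I$ satisfies*

$$\operatorname{dist}_{L^2}(T_{2t}A,\mathcal S_K)\le CR\exp(-cK/\log^2K),\qquad K\ge2.$$

*Proof.* Put $H=A^{1/2}$. Expand in the orthonormal Hermite polynomials $\mathsf h_\alpha$ of a standard Gaussian vector $Z$:

$$H\big(e^{-u}x+\sqrt{1-e^{-2u}}\,Z\big)=\sum_\alpha F_\alpha^u(x)\,\mathsf h_\alpha(Z),\qquad A_k^u=\sum_{|\alpha|=k}F_\alpha^u(F_\alpha^u)^\top .$$

Then $\sum_kA_k^u=T_uA\preceq I$. For $0<u\le t$ and $\chi=(1-e^{-2u})/(1-e^{-2t})$, we have

$$F_\alpha^t=\chi^{-|\alpha|/2}\,T_{t-u}F_\alpha^u,\qquad T_{t-u}A_j^u=\sum_k\mathbb P\big(\mathrm{Bin}(k,\chi)=j\big)A_k^t.\tag{13}$$

The first identity holds because $F_\alpha^u=(1-e^{-2u})^{|\alpha|/2}T_u\partial^\alpha H/\sqrt{\alpha!}$ for polynomial $H$, and it extends by density. For the second, note that $\sum_kw^kA_k^u(x)$ is the expected product of two copies of $H$ whose noises $Z$ have correlation $w$. Applying $T_{t-u}$ gives the same expression at time $t$, with correlation $1-\chi+\chi w$. Now compare coefficients of $w^j$.

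**Terms with small $k$.** By Weissler's theorem [23], the operator $U_w$ that multiplies the $k$th chaos by $w^k$ is a contraction on $L^4$ for $w$ in the lens

$$\Omega=\{w\in\mathbb C:\ |w\pm i/\sqrt3|<2/\sqrt3\}.$$

The same holds for Hilbert-valued functions, by averaging over complex Gaussian projections.

Let $\phi$ map the unit disc conformally onto $\Omega$, with $\phi(0)=0$ and $\phi'(0)>0$. For $g\in L^4$, the $j$th Taylor coefficient of $w\mapsto U_{\phi(w)}g$ is a polynomial of degree at most $j$. By Cauchy's estimate, its $L^4$ norm is at most $\|g\|_4$. So $T_{t/2}g$ is within $C\vartheta^K\|g\|_4$ in $L^4$ of a polynomial of degree $K$, where $\vartheta=\phi^{-1}(e^{-t/2})<1$.

Apply this to $g=(F_\alpha^{t/2})_{|\alpha|=k}$, which is bounded by $\sqrt R$. The first identity in (13), with $u=t/2$ and $\chi\ge1/2$, and Cauchy–Schwarz give

$$\operatorname{dist}_{L^2}(A_k^t,\mathcal S_K)\le CR\,2^k\vartheta^K.\tag{14}$$

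**Stopping.** Let $J=2^l$ with $l\ge1$. For $0\le i\le l$, define $u_i$ and $k_i$ by

$$1-e^{-2u_i}=2^{i-l}(1-e^{-2t}),\qquad k_i=8\cdot2^ii^2.$$

By concavity, $u_i\le2^it/J$. Consider the chain $\nu_l,\nu_{l-1},\dots,\nu_0$ with $\nu_{i-1}\sim\mathrm{Bin}(\nu_i,1/2)$. Say that it *stops at $i$* if $i$ is the smallest index with $\nu_i>k_i$. By (13),

$$T_tA=\sum_{k\le k_l}\mathbb P(\text{no stop}\mid\nu_l=k)\,A_k^t+\sum_{i=0}^lT_{t-u_i}E_i,\qquad E_i=\sum_j\mathbb P(\text{stop at }i\mid\nu_i=j)\,A_j^{u_i}.$$

Since $k_0=0$, the matrix $E_0$ is a conditional variance of $H$. As $0\preceq H\preceq I$, this gives $E_0\preceq I/4$.

For $i\ge1$ we have $k_{i-1}/k_i\le\frac12-\frac1{2i}$. Hoeffding's inequality then gives $E_i\preceq e^{-4\cdot2^i}I$. Call these bounds $a_0,a_1,\dots$. They satisfy

$$\sum_ia_i\le\tfrac12,\qquad\sum_ia_ie^{Ju_i/t}\le\frac e4+\sum_{i\ge1}e^{-3\cdot2^i}<1.$$

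Let $\Delta(u)$ be the supremum of $\operatorname{dist}_{L^2}(T_uA,\mathcal S_K)$ over all $0\preceq A\preceq I$. Put $\Delta_0=CR\,2^{k_l+1}\vartheta^K$. The decomposition and (14) give

$$\Delta(u)\le\Delta_0+\sum_ia_i\,\Delta(u-u_i)\qquad(u\ge t).$$

Since $\Delta\le\sqrt R$, induction in steps of length $u_0$ gives $\Delta(u)\le2\Delta_0+\sqrt R\,e^{J(1-u/t)}$ for all $u\ge0$.

Take $u=2t$, and let $J$ be the largest power of two such that $k_l\le K/C_t$, for a large constant $C_t$. Then $J\ge cK/\log^2K$ and $\Delta_0\le CRe^{-J}$. Bounded values of $K$ are covered by enlarging $C$. ∎

*Proof of Lemma 3.5.* Suppose $\mathbb P(\mathcal G)\to1$ along a subsequence, and put $N=\lfloor\theta p\rfloor$. Shrink $\mathcal G$ so that $\|Y\|\le3\sqrt p$ on it.

On $\mathcal G$, select $\ell(Y)$, $\Theta(Y)$ and $A(Y)\succeq0$ measurably, with $F=\operatorname{tr}(AQ)$. Set $A=0$ off $\mathcal G$. Since $F\le Cp$ on $\mathcal G$, (7) lets us assume that $\operatorname{tr}Q(s)\le R$ and $A\preceq CpI$.

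**The planted model.** Fix a small $\zeta>0$, and let $\mathcal T=\{s:|\|s\|^2-p|\le\zeta p\}$. Then $\mathbb P(\mathcal T)\to1$.

For $s\in\mathcal T$ and $0\le\gamma\le1-\zeta$, let $\mathsf L_s^\gamma(Y)$ be the likelihood ratio of $N$ independent rows with law $N(0,I-\gamma ss^\top/p)$ against standard Gaussian rows. Its chaos expansion has the form $\sum_k\gamma^kH_k(Y,s)$, with $H_k$ in the chaos of order $2k$. A Gaussian integral gives

$$\mathbb E_Y\,\mathsf L_s^\gamma\mathsf L_{s'}^\gamma=\big(1-\gamma^2\langle s,s'\rangle^2/p^2\big)^{-N/2}.$$

Let $\mathsf K_s^\gamma=\sum_{k\le K}\gamma^kH_k$, where $K=\lfloor c'p\rfloor$ for a small constant $c'$. With $(x)_k$ denoting the rising factorial,

$$0\le\mathbb E_Y\,\mathsf K_s^\gamma\mathsf K_{s'}^\gamma\le\kappa(s,s'):=\sum_{k\le K}\frac{(N/2)_k}{k!}\Big(\frac{\langle s,s'\rangle}p\Big)^{2k}.$$

**Bounding the kernel.** Let $s'$ be an independent copy of $s$, and put $\xi=\langle s,s'\rangle/\sqrt p$. Choose $a>1$ with $a^2\theta<1$. The summands $s_is_i'$ are bounded, centered and of unit variance. Hence $\mathbb Ee^{x\xi}\le e^{ax^2/2}$ for $|x|\le c\sqrt p$.

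Using $|\xi|^j\le(j/ex)^je^{x|\xi|}$ with $x^2=j/a$, we get $\mathbb E|\xi|^j\le2(aj/e)^{j/2}$ for real $0<j\le c^2p$. Since $k!\ge(k/e)^k$, the $k$th term of $\kappa$ has $L^a$ norm at most $2\big(a^2(N+2k)/p\big)^k$. For small $c'$ these bounds are summable, so $\|\kappa\|_{L^a}\le C$.

Let $a'$ be the exponent conjugate to $a$. By Hölder's inequality, every Hilbert-valued function $w(s)$ satisfies

$$\big\|\mathbb E_s[\mathbf 1_{\mathcal T}\,\mathsf K_s^\gamma\,w(s)]\big\|_{L^2(Y)}\le C\,\big\|\langle w(s),w(s')\rangle\big\|_{L^{a'}}^{1/2}.\tag{15}$$

The right side has the following orders.

| $w$ | $1$ | $s$ | $ss^\top$ | $\sum_ih_i(s_i)$ | $Q(s)$ |
|---|---|---|---|---|---|
| bound | $O(1)$ | $O(p^{1/4})$ | $O(\sqrt p)$ | $O(\sqrt p)$ | $O(R)$ |

Take $\gamma=(1-\zeta)^2$, and define $\Psi(\cdot)=\mathbb E_s\mathbb E_Y[\mathbf 1_{\mathcal T}\,\mathsf K_s^\gamma\,(\cdot)]$. We estimate $\Psi(\mathbf 1_{\mathcal G}F)$ in two ways.

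**It is negative.** By (15) and Cauchy–Schwarz, the terms in $\ell$, $\Theta$ and $h_i$ contribute $O(p^{3/4})$. Also $\Psi(\mathbf 1_{\mathcal G})=1-o(1)$.

The matrix $\mathbf 1_{\mathcal G^c}Y^\top Y/p$ has $L^2$ norm $o(\sqrt p)$. So dropping $\mathbf 1_{\mathcal G}$ from the term $\|Ys\|^2/p$ changes its contribution by $o(p)$. That term has degree two in $Y$, so the truncation does not affect it:

$$\Psi(\|Ys\|^2/p)=N\,\mathbb E_s\Big[\mathbf 1_{\mathcal T}\frac{\|s\|^2}p\Big(1-\gamma\frac{\|s\|^2}p\Big)\Big]\le6\zeta p.$$

Choose $\zeta<\omega/(24C_0)$. Then $\Psi(\mathbf 1_{\mathcal G}F)\le-\omega p/2$ for large $p$.

**It is almost nonnegative.** Put $\mathsf M(Y)=\mathbb E_s[\mathbf 1_{\mathcal T}\,\mathsf K_s^{1-\zeta}(Y)\,Q(s)]$, and choose $t$ with $e^{-4t}=1-\zeta$. Then $T_{2t}\mathsf K_s^{1-\zeta}=\mathsf K_s^\gamma$, so

$$\Psi(\mathbf 1_{\mathcal G}F)=\mathbb E_Y\operatorname{tr}\big((T_{2t}A)\,\mathsf M\big).$$

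Every $P\in\mathcal S_K$ has degree at most $2K$. Therefore

$$\mathbb E_Y\operatorname{tr}(P\mathsf M)=\mathbb E_s\mathbb E_Y\big[\mathbf 1_{\mathcal T}\,\mathsf L_s^{1-\zeta}\operatorname{tr}(PQ(s))\big]\ge0.$$

By (15), $\|\mathsf M\|_{L^2}\le CR$. Lemma B.1, applied to $A/(Cp)$, now gives

$$\Psi(\mathbf 1_{\mathcal G}F)\ge-CpR^2\exp(-cp/\log^2p)=-o(1),$$

because $\log R=o(p/\log^2p)$. The two estimates contradict each other. ∎
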